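\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\Nn}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\Q}{\mathcal Q}
\renewcommand{\P}{\mathcal P}
\renewcommand{\L}{\mathcal L}
\newcommand{\Hh}{\mathcal H}
\newcommand{\sI}{\mathscr I}
\newcommand{\sJ}{\mathscr J}
\newcommand{\sC}{\mathscr C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ca}{\curvearrowright}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Out}{Out}
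\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\id}{id}

\title{Property (T) group factors with prescribed Jones index sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every countable group $\Gamma$ we construct a continuum of ICC property (T) groups $G$ whose factors $\L(G)$ are pairwise not virtually isomorphic and have $\mathrm{Vec}_\Gamma$ as their category of finite index bimodules. The Jones index set of $\L(G)$ then consists of the numbers $n^2|F|$, where $n\in\N$ and $F\leqslant\Gamma$ is finite. In particular, a continuum of different index sets occurs. When $\Gamma$ is trivial, the index set consists of the perfect squares and every finite index subfactor is trivial. This answers two questions of Chifan and Lim, and it contains their realization of the set of all positive integers as a special case.
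\end{abstract}

\section{Introduction}

Jones' theorem \cite{Jon83} confines the index of a subfactor to $\{4\cos^2(\pi/n)\mid n\geq3\}\cup[4,\infty]$, but it does not say which values are attained inside a given II$_1$ factor $\M$. We write $\sI(\M)$ for the set of finite indices of subfactors of $\M$, and $\sI_{\rm irr}(\M)$ for the set of those attained by irreducible subfactors. The \emph{trivial} subfactors $\Nn\subseteq\Nn\otimes\mathbb M_n(\mathbb C)$ show that $\sI(\M)$ always contains $\N^2=\{n^2\mid n\in\N\}$. Vaes \cite{Va09} found a factor with no other finite index subfactors, and further bimodule categories were computed in \cite{Va08,FV10}. None of these factors has property (T).

Property (T) forces $\sI(\M)$ to be countable \cite{Pop86}, and de la Harpe \cite[Problem 5]{dlH95} asked what $\sI(\L(G))$ can be for an ICC property (T) group $G$. Chifan, Ioana, Osin and Sun \cite{CIOS24} proved that $\sI(\L(G))\subseteq\N$ for many wreath-like products, and conjectured that this always holds. The first exact computation is due to Chifan and Lim \cite{CL25}, who produced a continuum of such groups with $\sI(\L(G))=\sI_{\rm irr}(\L(G))=\N$. They also produced groups for which the index $2$, or both $2$ and $3$, is missing, without determining the index sets. They asked which sets between $\N^2$ and $\N$ occur, whether $\N^2$ occurs, and whether all finite index subfactors of $\L(G)$ can be trivial. More recently, a description of the finite index bimodules of property (T) lattice factors was announced in \cite{OAI26a}.

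The last two questions require a group with no finite quotients. Indeed, if $K$ is a nontrivial finite quotient of $G$ and $p$ is a prime dividing $|K|$, then $G$ has subgroups of index $|K|$ and $|K|/p$, and these are not both squares. The groups of \cite{CIOS24,CL25} have infinite residually hyperbolic quotients. Hence an example among them would require a hyperbolic group that is not residually finite. Such a group was announced only recently \cite{OAI26b}. We do not use it, and work instead with a different class of groups.

\subsection{Main results}

Our groups are wreath-like products in the sense of \cite{CIOS23a}, except that the base is allowed to depend on the orbit.

\begin{defn}\label{class}
A group $G$ belongs to the class $\sC$ if it has property (T), has no proper subgroup of finite index, and is an extension
$$1\to V=\bigoplus_{i\in I}A_i\to G\overset{\kappa}{\to}B\to1$$
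with the following properties.
\begin{enumerate}
\item[(C1)] Each $A_i$ is an infinite abelian group. There is an action $B\ca I$ with infinite orbits such that $gA_ig^{-1}=A_{\kappa(g)i}$, and $g$ centralizes $A_i$ whenever $\kappa(g)i=i$.
\item[(C2)] $B$ is torsion-free and bi-exact.
\item[(C3)] There are $i_1,i_2\in I$ whose stabilizers in $B$ are non-amenable and intersect trivially.
\end{enumerate}
\end{defn}

Groups in $\sC$ are ICC (see Section \ref{sec3}). Two II$_1$ factors are \emph{virtually isomorphic} if they admit a nonzero finite index bimodule. For a group isomorphism $\gamma:G\to H$, let $\Hh_\gamma$ be the $\L(G)$-$\L(H)$ bimodule $\ell^2(H)$ with $u_g\cdot\xi\cdot v_h=v_{\gamma(g)}\xi v_h$. Here $u_g$ and $v_h$ are the canonical unitaries.

\begin{main}\label{A}
Let $G,H\in\sC$. Every finite index $\L(G)$-$\L(H)$ bimodule is a direct sum of bimodules $\Hh_\gamma$. Equivalently, if $\Theta:\L(G)\to\L(H)^t$ is a unital embedding with finite index image, then $t\in\N$ and, after a unitary conjugation,
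$$\Theta(u_g)={\rm diag}(v_{\gamma_1(g)},\dots,v_{\gamma_t(g)})\quad\text{for all }g\in G,$$
where $\gamma_1,\dots,\gamma_t:G\to H$ are isomorphisms.
\end{main}

We will show that every countable group is the outer automorphism group of a member of $\sC$. This leads to our main result, in which $\mathrm{Vec}_\Gamma$ denotes the category of finite dimensional $\Gamma$-graded Hilbert spaces.

\begin{main}\label{B}
Let $\Gamma$ be a countable group. There is a continuum of ICC property (T) groups $(G_j)_{j\in J}$ such that the factors $\L(G_j)$ are pairwise not virtually isomorphic, the tensor category of finite index $\L(G_j)$-bimodules is $\mathrm{Vec}_\Gamma$, and
$$\sI(\L(G_j))=\{n^2|F|\mid n\in\N,\ F\leqslant\Gamma\text{ finite}\},\qquad \sI_{\rm irr}(\L(G_j))=\{|F|\mid F\leqslant\Gamma\text{ finite}\}.$$
If $\Gamma=\{1\}$, then $\sI(\L(G_j))=\N^2$ and every finite index subfactor of $\L(G_j)$ is trivial.
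\end{main}

\begin{maincor}\label{C}
Let $\mathcal D\subseteq\N$ be nonempty and closed under taking divisors. There is a continuum of ICC property (T) groups $G$, with pairwise not virtually isomorphic factors, such that $\sI_{\rm irr}(\L(G))=\mathcal D$ and $\sI(\L(G))=\{n^2d\mid n\in\N,\ d\in\mathcal D\}$.
\end{maincor}

The case $\mathcal D=\N$ recovers the index computation of \cite{CL25}. Taking for $\mathcal D$ the odd integers, or the integers coprime to $6$, gives exact counterparts of their examples with missing indices. Taking $\mathcal D=\{1\}\cup\Pi$ shows that the primes in $\sI(\L(G))$ can form any given set $\Pi$. So there is a continuum of index sets.

Finite extensions of our groups give further sets. For a countable group $\Gamma$ and a finite subgroup $K\leqslant\Gamma$, put
$$\sJ(\Gamma,K)=\left\{\frac{(|Kx_1F|+\dots+|Kx_mF|)^2}{|K|\,|F|}\ \middle|\ F\leqslant\Gamma\text{ finite},\ m\in\N,\ x_1,\dots,x_m\in\Gamma\right\}.$$

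\begin{main}\label{D}
Every set $\sJ(\Gamma,K)$ equals $\sI(\L(G))$ for a continuum of ICC property (T) groups $G$ with pairwise not virtually isomorphic factors.

Conversely, suppose that an ICC property (T) group $G$ has a smallest finite index subgroup $G_0$, and that every finite index $\L(G_0)$-bimodule is a direct sum of bimodules $\Hh_\gamma$. Then $\sI(\L(G))$ is one of the sets $\sJ(\Gamma,K)$.
\end{main}

For example, $\sJ(K,K)=\{n^2[K:F]\mid n\in\N,\ F\leqslant K\}$. For the alternating group $K=A_6$ this set contains $6$ but no prime.

These results fall short of a full solution of de la Harpe's problem. The list in Theorem \ref{D} is complete only under the two hypotheses stated there, and we neither prove nor disprove the integrality conjecture of \cite{CIOS24}. Its analogue for twisted group factors is false. Suzuki \cite{Suz26} constructed such factors with property (T) and with some $t\neq1$, $t\in\N$, in the fundamental group, and these have subfactors of index $2+t+t^{-1}$.

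We close with a comment on the proofs. In \cite{CIOS23a,CIOS24,CL25} the algebra $\L(V)$ is located using the dichotomy of Popa and Vaes \cite{PV14}, and this is why hyperbolic quotients are needed there. We locate it using condition (C3) and Ozawa's theorem on commutants, which needs only bi-exactness. The rest of the proof of Theorem \ref{A} follows the scheme of \cite{Va08,CIOS23a,CIOS24}, based on Popa's cocycle superrigidity theorem and on \cite{IPV13}.

The construction of the groups borrows from \cite{CIOS23b} the combination of a Rips construction with quotients of the relation module of a Dehn filling. That paper realizes every countable group as $\Out(\L(G))$ for a property (T) group $G$. We control automorphisms by labelling each cyclic subgroup of $B$ with its own prime.

\section{Preliminaries}

\subsection{Finite index bimodules}

A bimodule ${}_\M\Hh_\Nn$ over II$_1$ factors has \emph{finite index} if both of its dimensions are finite. It is then a finite direct sum of irreducible bimodules. We set $\ind(\Hh)=\dim({}_\M\Hh)\dim(\Hh_\Nn)$. This number does not change when $\Nn$ is amplified.

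A finite index subfactor $\Nn\subseteq\M$ gives the bimodule ${}_\M L^2(\M)_\Nn$, with index $[\M:\Nn]$ and endomorphism algebra $\Nn'\cap\M$. Conversely, every nonzero finite index bimodule takes this form once $\Nn$ is amplified so as to make the left dimension $1$. Hence
\begin{equation}\label{indexset}
\sI(\M)=\{\ind(\Hh)\mid \Nn\text{ a II$_1$ factor},\ {}_\M\Hh_\Nn\neq0\text{ of finite index}\},
\end{equation}
and $\sI_{\rm irr}(\M)$ is obtained by restricting to irreducible $\Hh$.

\subsection{Bi-exact groups}

A countable group $G$ is \emph{bi-exact relative to} a normal subgroup $V$ if it is exact and there is a map $\mu:G\to\Prob(G)$ such that, for all $s,t\in G$,
$$\|\mu(sxt)-s\mu(x)\|_1\to0\quad\text{as }xV\to\infty\text{ in }G/V.$$
It is \emph{bi-exact} if this holds for $V=\{1\}$. Amenable groups, hyperbolic groups, and subgroups of bi-exact groups are bi-exact; see \cite[Chapter 15]{BO08}. The following lemma is standard.

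\begin{lem}\label{lift}
If $G$ is finitely generated, $V\lhd G$ is amenable and $B=G/V$ is bi-exact, then $G$ is bi-exact relative to $V$.
\end{lem}

\begin{proof}
Exactness passes to extensions. Let $S\ni1$ be a finite symmetric generating set of $G$, and let $|\cdot|$ be the induced word length on $B$. Let $\sigma:B\to G$ be a section of the quotient map $\kappa$. Let $\mu:B\to\Prob(B)$ witness bi-exactness; we may assume that each $\mu(b)$ has finite support.

Choose $\nu_j\in\Prob(V)$ with $\|n\nu_j-\nu_j\|_1\leq1/j$ for the finitely many elements $n=\sigma(\kappa(s)c)^{-1}s\sigma(c)$, where $s\in S$, $c\in{\rm supp}\,\mu(b)$ and $|b|\leq j$. Let $\bar\nu_k$ be the average of $\nu_{k+1},\dots,\nu_{2k+1}$, so that $\|\bar\nu_k-\bar\nu_{k+1}\|_1=O(1/k)$. For $x\in G$ with $\kappa(x)=b$ put
$$\tilde\mu(x)=\sum_{c\in B}\mu(b)(c)\,\sigma(c)\bar\nu_{|b|}.$$
For $s,t\in S$ we get $\|\tilde\mu(sxt)-s\tilde\mu(x)\|_1\leq\|\mu(\kappa(sxt))-\kappa(s)\mu(b)\|_1+O(1/|b|)$, which tends to $0$ as $b\to\infty$. The case of arbitrary $s,t\in G$ follows by iteration.
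\end{proof}

We need Ozawa's theorem \cite[Theorem 15.1.5]{BO08} in the following case.

\begin{thm}\label{ozawa}
Let $H$ be bi-exact relative to $W\lhd H$, let $p\in\L(H)$ be a projection, and let $\mathcal B\subseteq p\L(H)p$ be an abelian von Neumann subalgebra with non-amenable relative commutant. Then $\mathcal B\prec_{\L(H)}\L(W)$. In particular, there is a nonzero $\eta\in p\L(H)$ with $\mathcal B\eta\subseteq\eta\L(W)$.
\end{thm}

\subsection{Cocycles}

The first result is Popa's cocycle superrigidity theorem \cite{Pop07}; see also \cite[Theorem 3.5]{CIOS24}.

\begin{thm}\label{popa}
Let $G$ have property (T) and act on a countable set $I$ with infinite orbits. Every measurable cocycle for $G\ca[0,1]^I$ with values in a countable group or a compact metrizable group is cohomologous to a homomorphism.
\end{thm}

The second is the abelian case of \cite[Theorem 3.3]{IPV13}. We write $\Delta(v_h)=v_h\otimes v_h$ for the comultiplication of a group von Neumann algebra.

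\begin{thm}\label{ipv}
Let $W$ be a countable abelian group and $\Omega\in\L(W)\overline\otimes\L(W)$ a unitary. Suppose that the flip of $\Omega$ is a scalar multiple of $\Omega$, and that $(\Omega\otimes1)(\Delta\otimes\id)(\Omega)$ is a scalar multiple of $(1\otimes\Omega)(\id\otimes\Delta)(\Omega)$. Then $\Omega=(w\otimes w)\Delta(w^*)$ for some unitary $w\in\L(W)$.
\end{thm}

\subsection{Relatively hyperbolic groups}

In this subsection $E$ is a finitely generated torsion-free group, hyperbolic relative to proper infinite subgroups $P_1,\dots,P_m$. Each $P_l$ is malnormal in $E$ \cite[Theorem 1.4]{Osi06}. A nontrivial element is \emph{loxodromic} if it is not conjugate into any $P_l$.

As $E$ is torsion-free, a subgroup is \emph{suitable} in the sense of \cite{Osi10} exactly when it is non-cyclic and contains a loxodromic element \cite[Lemma 3.3]{AMO07}. Suitable subgroups have trivial centralizer \cite[Section 2]{BeO08}. Every nontrivial normal subgroup of $E$ is suitable \cite[Lemma 7.1]{Osi16}.

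\begin{thm}[{\cite[Theorem 2.4 and its proof]{Osi10}}; see also \cite{BeO08}]\label{sc}
Let $S\leqslant E$ be suitable and $t_1,\dots,t_k\in E$. There are $w_1,\dots,w_k\in S$ such that the quotient $\bar E=E/\ncl{t_1w_1,\dots,t_kw_k}$ is torsion-free, each $P_l$ embeds in $\bar E$, the group $\bar E$ is hyperbolic relative to $P_1,\dots,P_m$, and the image of $S$ is suitable.
\end{thm}

The next statement combines \cite[Theorem 1.1]{Osi07}, \cite[Theorem 7.19]{DGO17} and Sun's Cohen--Lyndon theorem \cite{Sun20}. Compare \cite[Section 2]{CIOS24}.

\begin{thm}\label{dehn}
There is a finite set $\mathcal F\subseteq P_1\setminus\{1\}$ such that the following hold for every $N_1\lhd P_1$ disjoint from $\mathcal F$, where $N$ is the normal closure of $N_1$ in $E$.
\begin{enumerate}
\item The groups $P_1/N_1,P_2,\dots,P_m$ embed in $E/N$, and $E/N$ is hyperbolic relative to them.
\item If $P_1/N_1$ is torsion-free, then so is $E/N$.
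\item The $E/N$-module $N/[N,N]$ is induced from the $P_1/N_1$-module $N_1/[N_1,N_1]$.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Section 7]{AMS16}}; see also \cite{MO10}]\label{ams}
Let $S\leqslant E$ be suitable and $\varphi:S\to E$ a homomorphism. Suppose that for every $s\in S$, some nonzero power of $\varphi(s)$ is conjugate in $E$ to a nonzero power of $s$. Then $\varphi$ is the restriction of an inner automorphism of $E$.
\end{thm}

\begin{thm}[\cite{Oya22,Oya23}]\label{oya}
If all $P_l$ are bi-exact, then $E$ is bi-exact. Moreover, every finitely generated $C'(1/33)$ group, finitely presented or not, is bi-exact.
\end{thm}

\section{Virtual isomorphisms between the factors of groups in $\sC$}\label{sec3}

We start with some remarks on a group $G\in\sC$. The group $G$ is finitely generated and has no nontrivial finite quotients. By Malcev's theorem, every homomorphism from $G$ to a compact Lie group is trivial.

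If $g\in G\setminus V$, then $\kappa(g)$ moves some $i\in\{i_1,i_2\}$, and the elements $aga^{-1}$, $a\in A_i$, are pairwise distinct. Thus
\begin{equation}\label{conj}
\{aga^{-1}\mid a\in A_{i_1}\oplus A_{i_2}\}\text{ is infinite for every }g\in G\setminus V.
\end{equation}
Nontrivial elements of $V$ have infinite conjugacy classes because the orbits in $I$ are infinite. So $G$ is ICC.

By (C1), the action of $B$ on $X=\widehat V=\prod_i\widehat{A_i}$ is isomorphic to the generalized Bernoulli action $B\ca[0,1]^I$. It is weakly mixing, and it is essentially free because $B\ca I$ is faithful by (C3). Theorem \ref{popa} applies to the actions of $B$ and of $G$ on $X$ and on $X\times X$.

\begin{proof}[Proof of Theorem \ref{A}]
Keep the notation $V,B,X,\kappa$ for $G$, and write $W,D,Y,\kappa_H$ for the corresponding data of $H$. Put
$$\M=\L(G),\qquad\P=\L(V)=L^\infty(X),\qquad\Nn=\L(H),\qquad\Q=\L(W)=L^\infty(Y).$$
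It suffices to treat an irreducible finite index bimodule ${}_\M\Hh_\Nn$. Denote the left and right actions by $\lambda$ and $\rho$, and let $\A$ be the abelian von Neumann algebra generated by $\lambda(\P)$ and $\rho(\Q)$. The unitaries $\lambda(u_g)\rho(v_h^*)$ normalize $\A$ and induce an action of $B\times D$ on it. This action is ergodic because $\Hh$ is irreducible.

\begin{claim}\label{c1}
For $i\in\{i_1,i_2\}$, the projections $q\in\A$ satisfying $\lambda(\L(A_i))q\subseteq\rho(\Q)q$ have supremum $1$.
\end{claim}

\noindent\emph{Proof of Claim \ref{c1}.}
Let $1-r$ be the supremum and suppose $r\neq0$. The non-amenable group $G_i=\kappa^{-1}({\rm Stab}_B(i))$ contains $A_i$ in its center. Our family of projections is invariant under conjugation by $\rho(v_h)$, $h\in H$, and by $\lambda(u_g)$, $g\in G_i$. So $r$ commutes with $\rho(\Nn)$ and $\lambda(\L(G_i))$.

Let $\mathcal S$ be the finite von Neumann algebra of operators on $r\Hh$ commuting with $\rho(\Nn)$ and $\lambda(\L(A_i))$. It contains $\lambda(\L(G_i))r$ as a unital subalgebra. Since $\L(G_i)$ has no amenable direct summand, neither does $\mathcal S$. We can therefore choose a nonzero projection $r_0\in\mathcal S$ with $\dim((r_0\Hh)_\Nn)\leq1$, and then $r_0\mathcal Sr_0$ is non-amenable.

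Identify $r_0\Hh$ with $pL^2(\Nn)$ for a projection $p\in\Nn$. The subalgebra $\lambda(\L(A_i))r_0\subseteq p\Nn p$ has relative commutant $r_0\mathcal Sr_0$. Lemma \ref{lift} and Theorem \ref{ozawa} give a nonzero $\eta\in r_0\Hh$ with $\lambda(\L(A_i))\eta\subseteq\rho(\Q)\eta$.

Let $q\in\A$ be the smallest projection fixing $\eta$, so that $0\neq q\leq r$. Any $x\in\A$ with $x\eta=0$ satisfies $xq=0$. Hence $q$ belongs to our family, contradicting $q\leq r$. \hfill$\blacksquare$

\begin{claim}\label{c2}
There are nonzero projections $q_0,q_0'\in\A$ with $\A q_0=\lambda(\P)q_0$ and $\A q_0'=\rho(\Q)q_0'$.
\end{claim}

\noindent\emph{Proof of Claim \ref{c2}.}
By Claim \ref{c1}, some product $q$ of a projection from each of the two families is nonzero. For every $a\in A_{i_1}\oplus A_{i_2}$ there is then a unitary $y_a\in\Q$ with $\lambda(u_a)q=\rho(y_a)q$. For $\eta,\eta'\in q\Hh$, the function $f(g)=\langle\lambda(u_g)\eta,\eta'\rangle$ satisfies
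$$f(a^{-1}ga)=\langle\lambda(u_g)\rho(y_a)\eta,\rho(y_a)\eta'\rangle=f(g).$$
As $\lambda$ is normal, $f$ vanishes at infinity. By \eqref{conj}, it vanishes outside $V$.

Thus the subspaces $\lambda(u_g)q\Hh$, $gV\in G/V$, are mutually orthogonal. In other words, the left $\M$-module $L^2(\M)\otimes_\P q\Hh$ embeds in $\Hh$. This gives $\dim({}_\P\,q\Hh)\leq\dim({}_\M\Hh)<\infty$.

Consequently the disintegration of $q\Hh$ over $X$ has finite dimensional fibers. The algebra $\A q$ disintegrates accordingly. A measurable choice of a minimal projection in each of its nonzero fibers defines $q_0$. The same argument applied to the conjugate bimodule gives $q_0'$. \hfill$\blacksquare$

\medskip
Write $\A=L^\infty(Z)$, with $B\times D$ acting ergodically on $Z$. There are nonsingular maps $p_X:Z\to X$ and $p_Y:Z\to Y$, where $p_X$ is $B$-equivariant and $D$-invariant, while $p_Y$ is $D$-equivariant and $B$-invariant. In particular, $B$ and $D$ each act essentially freely on $Z$. We ignore null sets from now on.

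By Claim \ref{c2} and ergodicity, $Z$ has a countable partition into pieces on which both $p_X$ and $p_Y$ are nonsingular isomorphisms onto their images. Hence
$$m(U)=\int_X|U\cap p_X^{-1}(x)|\,dx\qquad\text{and}\qquad m'(U)=\int_Y|U\cap p_Y^{-1}(y)|\,dy$$
are $\sigma$-finite $B\times D$-invariant measures in the measure class of $Z$. By ergodicity they are proportional, and the multiplicity of $\A$ on $\Hh$ is a constant $d\in\N\cup\{\infty\}$.

\begin{claim}\label{c3}
We have $d<\infty$. There are an isomorphism $\delta:B\to D$ and a fundamental domain $Z_0$ for $D\ca Z$ which is invariant under all $(b,\delta(b))$ and on which $p_X$ and $p_Y$ are bijective.
\end{claim}

\noindent\emph{Proof of Claim \ref{c3}.}
Each $D$-orbit lies in a fiber of $p_X$, so it meets each piece of the partition at most once. Selecting in each orbit its point in the first piece it meets gives a measurable fundamental domain $Z_0$. For any such domain,
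\begin{equation}\label{induced}
\Hh\cong(1_{Z_0}\Hh)\otimes_\Q L^2(\Nn)\quad\text{as right $\Nn$-modules}.
\end{equation}
So $d\,m'(Z_0)=\dim(\Hh_\Nn)<\infty$, and both $d$ and $m(Z_0)$ are finite. The number of $D$-orbits in $p_X^{-1}(x)$ is a $B$-invariant function of $x$. It is therefore a constant $k=m(Z_0)\in\N$.

Identify $Z=X\times\{1,\dots,k\}\times D$, with $D$ acting by right translation. The action of $B$ commutes with that of $D$, so it is given by a cocycle $B\times X\to D^k\rtimes S_k$. By Theorem \ref{popa} we may change coordinates and assume that this cocycle is a homomorphism. Since $B$ has no nontrivial finite quotients, it takes values in $D^k$. Ergodicity now forces $k=1$. Thus
$$Z=X\times D,\qquad(b,e)\cdot(x,e_0)=(bx,\delta(b)e_0e^{-1})$$
for a homomorphism $\delta:B\to D$. We redefine $Z_0=X\times\{1\}$.

By symmetry, every fiber of $p_Y$ is a single $B$-orbit, and $B\ca Z$ has a fundamental domain of finite measure. The subgroup $\ker\delta$ then also has a fundamental domain, and it acts freely on the set $Z_0$ of finite measure. So it is finite, and it is trivial by (C2).

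If $\mathcal T$ is a transversal for $\delta(B)\backslash D$, then $X\times\mathcal T$ is a fundamental domain for $B$. Hence $\mathcal T$ is finite, and so $\delta(B)=D$. It follows that $Z_0$ is a fundamental domain for $B$ as well, and $p_Y$ is bijective on it. \hfill$\blacksquare$

\medskip
Claim \ref{c3} yields a nonsingular isomorphism $\Phi=p_Y\circ(p_X|_{Z_0})^{-1}:X\to Y$ with $\Phi(bx)=\delta(b)\Phi(x)$. It preserves measure, by ergodicity. For $g\in G$ choose $h_g\in H$ with $\kappa_H(h_g)=\delta(\kappa(g))$.

\begin{claim}\label{c4}
We have $d=1$, and $\Hh$ is the bimodule of an isomorphism $\Theta:\M\to\Nn$ such that $\Theta(u_g)=w_gv_{h_g}$ for unitaries $w_g\in\Q$.
\end{claim}

\noindent\emph{Proof of Claim \ref{c4}.}
As a right $\Q$-module, $1_{Z_0}\Hh\cong\mathbb C^d\otimes L^2(\Q)$. By \eqref{induced} we may identify $\Hh=\mathbb C^d\otimes L^2(\Nn)$. The left action becomes an embedding $\Theta:\M\to\mathbb M_d(\mathbb C)\otimes\Nn$ with $\Theta(f)=1\otimes(f\circ\Phi^{-1})$ for $f\in\P$.

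Since $\lambda(u_g)\rho(v_{h_g}^*)$ preserves $1_{Z_0}\Hh$, the unitary $w_g=\Theta(u_g)(1\otimes v_{h_g}^*)$ lies in $\mathbb M_d(\mathbb C)\otimes\Q$. We have $h_gh_{g'}h_{gg'}^{-1}\in W$, so the classes of the $w_g$ modulo scalars form a cocycle for $G\ca Y$ with values in $PU(d)$.

By Theorem \ref{popa} this cocycle is cohomologous to a homomorphism $G\to PU(d)$, which must be trivial. After conjugating $\Theta$ by a unitary in $\mathbb M_d(\mathbb C)\otimes\Q$, we may assume that all $w_g$ lie in $1\otimes\Q$. Then $\Theta(\M)\subseteq1\otimes\Nn$, so $d=1$ by irreducibility. Finally, $\Theta(\M)$ contains $\Q$ and all $v_{h_g}$, so $\Theta$ is onto. \hfill$\blacksquare$

\medskip
It remains to remove the unitaries $w_g$. Put $U_g=\Theta(u_g)$. The unitaries
$$\Delta(U_g)(U_g\otimes U_g)^*=\Delta(w_g)(w_g\otimes w_g)^*\in\Q\overline\otimes\Q$$
form a $\mathbb T$-valued cocycle for $G\ca Y\times Y$. Since $G$ has no nontrivial characters, Theorem \ref{popa} gives a unitary $\Omega\in\Q\overline\otimes\Q$ with
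\begin{equation}\label{omega}
\Delta(U_g)=\Omega^*(U_g\otimes U_g)\Omega\quad\text{for all }g\in G.
\end{equation}
The flip of $\Omega$ also satisfies \eqref{omega}. By coassociativity, both $(\Omega\otimes1)(\Delta\otimes\id)(\Omega)$ and $(1\otimes\Omega)(\id\otimes\Delta)(\Omega)$ conjugate $(\Delta\otimes\id)\Delta(U_g)$ to $U_g^{\otimes3}$. As $G\ca Y$ is weakly mixing, the hypotheses of Theorem \ref{ipv} hold. So $\Omega\Delta(w)=w\otimes w$ for a unitary $w\in\Q$.

Now \eqref{omega} reads $\Delta(w^*U_gw)=w^*U_gw\otimes w^*U_gw$. Comparing Fourier coefficients gives $w^*U_gw=v_{\gamma(g)}$ for some $\gamma(g)\in H$. Since $\Theta$ is an isomorphism, so is $\gamma:G\to H$, and $\Hh\cong\Hh_\gamma$.
\end{proof}

\section{Groups in $\sC$ with prescribed outer automorphisms}

\begin{thm}\label{groups}
For every countable group $\Gamma$ there is a continuum of pairwise non-isomorphic groups $G\in\sC$ with $\Out(G)\cong\Gamma$.
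\end{thm}

\begin{proof}
Embed $\Gamma\times\Z$ in a two-generated group $\Gamma_1=\langle x_1,x_2\mid r_1,r_2,\dots\rangle$. Then $[\Gamma_1:\Gamma]=\infty$. We use four torsion-free groups as building blocks.
\begin{itemize}
\item $T$ is an infinite hyperbolic group with property (T), for instance a torsion-free cocompact lattice in $Sp(2,1)$.
\item $\mathbb F$ is the free group of rank $3$.
\item $P=U\wr\Z$, where $U$ is the integral Heisenberg group. It is finitely generated and amenable. Fix $1\neq z\in[U,U]$. Any homomorphism from $P$ to a finite group kills a nonzero element of $\Z$. It therefore makes the image of $U$ abelian, and kills $z$.
\item $R$ is given by the Rips construction \cite{Rip82}. Its generators are $x_1,x_2,a,b$. Its relations equate each of the words $x_l^{\pm1}ax_l^{\mp1}$, $x_l^{\pm1}bx_l^{\mp1}$ and $r_k$ with a word $ab^{n+1}ab^{n+2}\cdots ab^{n+1000}$. We use disjoint ranges of exponents for different relations, with $n$ large compared with the length of the other side. The presentation then satisfies $C'(1/33)$ and has no proper powers. So $R$ is torsion-free \cite[Chapter V]{LS77}, and it is bi-exact by Theorem \ref{oya}. The subgroup $\langle a,b\rangle$ is normal, with quotient $\Gamma_1$.
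\end{itemize}

\begin{claim}\label{g1}
There is a finitely generated torsion-free group $E$, hyperbolic relative to $\{\mathbb F,P,R\}$, with a normal subgroup $E_0\supseteq\mathbb F$ such that $E/E_0\cong\Gamma_1$ and $E_0$ has property (T) and no nontrivial finite quotients.
\end{claim}

\noindent\emph{Proof of Claim \ref{g1}.}
We apply Theorem \ref{sc} three times.

First apply it to $T*\mathbb F*P$, which is hyperbolic relative to $\{\mathbb F,P\}$. Take $S=T$, and let the $t_i$ be generators of $\mathbb F$ and $P$. The resulting group $T_1$ is a quotient of $T$.

Next apply it to $T_1$, with $S$ the normal closure of $z$ and the $t_i$ generators of $T_1$. The resulting group $T_2$ has property (T) and is normally generated by $z\in P$. So it has no nontrivial finite quotients.

Finally apply it to $T_2*R$, which is hyperbolic relative to $\{\mathbb F,P,R\}$. Take $S=T_2$. Let the $t_i$ be $a$, $b$, and the elements $x_l^{\pm1}yx_l^{\mp1}$, with $y$ in a finite generating set of $T_2$. Let $E$ be the resulting group and $E_0$ the image of $T_2$.

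By construction $E_0$ is normal and contains $a$ and $b$, so $E/E_0$ is a quotient of $R/\langle a,b\rangle=\Gamma_1$. All the added relators $t_iw_i$ lie in the kernel of the natural map $T_2*R\to\Gamma_1$. Hence $E/E_0=\Gamma_1$. \hfill$\blacksquare$

\medskip
Let $\mathcal F\subseteq\mathbb F$ be the finite set given by Theorem \ref{dehn}. Choose a long cyclically reduced word $w\in\mathbb F$ which involves all three generators, is not a proper power, and satisfies $C'(1/6)$. By Greendlinger's lemma, its normal closure $N_1$ in $\mathbb F$ avoids $\mathcal F$.

The one-relator group $\Sigma=\mathbb F/N_1$ is torsion-free and hyperbolic, and it contains a free group of rank $2$ by the Freiheitssatz; see \cite{LS77}. By Lyndon's identity theorem \cite{Lyn50}, $N_1/[N_1,N_1]\cong\Z[\Sigma]$. Let $N\leqslant E_0$ be the normal closure of $N_1$ in $E$, and put
$$\widetilde B=E/N,\qquad B=E_0/N.$$
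By Theorems \ref{dehn} and \ref{oya}, the group $\widetilde B$ is torsion-free, hyperbolic relative to $\{\Sigma,P,R\}$, and bi-exact. Moreover,
$$N/[N,N]\cong\Z[\widetilde B].$$
The normal subgroup $B$ contains $\Sigma$. So it is suitable, and in particular it is non-cyclic and different from $\Sigma$.

Let $\Lambda\leqslant\widetilde B$ and $E_\Gamma\leqslant E$ be the preimages of $\Gamma$. Since $[\widetilde B:\Lambda]=\infty$, the $\Lambda$-module $N/[N,N]$ is free of infinite rank. Thus \emph{every} countable $\Lambda$-module is a quotient of it.

Let $\mathscr S$ consist of $\Sigma$ and all nontrivial cyclic subgroups of $B$. Given an infinite set $\Pi$ of primes, fix a bijection $S\mapsto p_S$ from $\mathscr S$ onto $\Pi$. Define
$$V=\bigoplus_{S\in\mathscr S}V_S,\qquad V_S=\bigoplus_{\Lambda/S}\Big(\bigoplus_{\N}\Z/p_S\Z\Big),$$
where $\Lambda$ acts on $V_S$ by permuting the summands indexed by $\Lambda/S$. Choose a $\Lambda$-equivariant surjection $N/[N,N]\to V$, and let $N_\Pi$ be the kernel of $N\to V$. It is normal in $E_\Gamma$. Put
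$$\widetilde G=E_\Gamma/N_\Pi,\qquad G=E_0/N_\Pi.$$
Then $V\lhd G\lhd\widetilde G$, with $G/V=B$, $\widetilde G/V=\Lambda$ and $\widetilde G/G=\Gamma$.

We check that $G\in\sC$, with $I=\bigsqcup_{S\in\mathscr S}\Lambda/S$. As a quotient of $E_0$, the group $G$ has property (T) and no proper subgroup of finite index. The stabilizers of $B\ca I$ are proper subgroups of $B$, so all orbits are infinite and (C1) holds. Condition (C2) holds because $B\leqslant\widetilde B$. For (C3), take the cosets $\Sigma$ and $c\Sigma$ with $c\in B\setminus\Sigma$, and use that $\Sigma$ is non-amenable and malnormal.

Since $B$ is torsion-free, $V$ is the set of torsion elements of $G$. In particular $\Pi$ is an isomorphism invariant of $G$, so we obtain a continuum of groups. The next claim finishes the proof.

\begin{claim}\label{g2}
Conjugation defines an isomorphism $\widetilde G\to\Aut(G)$.
\end{claim}

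\noindent\emph{Proof of Claim \ref{g2}.}
An element of $\widetilde G$ centralizing $G$ lies in $V$, because $B$ has trivial centralizer in $\widetilde B$. It is then trivial, because $G$ is ICC. So the map is injective.

Let $\varphi\in\Aut(G)$. It preserves $V$ and each primary component $V_S$, and it induces an automorphism $\bar\varphi$ of $B$. A subgroup $S\in\mathscr S$ fixes a nonzero element of $V_S$, so $\bar\varphi(S)$ does too. The support of the latter element is a nonempty finite $\bar\varphi(S)$-invariant subset of $\Lambda/S$. Therefore
\begin{equation}\label{marker}
\text{a finite index subgroup of }\bar\varphi(S)\text{ lies in }c_SSc_S^{-1}\text{ for some }c_S\in\Lambda.
\end{equation}
Applied to the cyclic subgroups, \eqref{marker} is the hypothesis of Theorem \ref{ams}. So $\bar\varphi$ is conjugation by some $c\in\widetilde B$. Applied to $\Sigma$, it shows that $c\Sigma c^{-1}\cap c_\Sigma\Sigma c_\Sigma^{-1}$ is nontrivial. Malnormality gives $c\in c_\Sigma\Sigma\subseteq\Lambda$.

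After composing $\varphi$ with conjugation by an element of $\widetilde G$, we may thus assume $\bar\varphi=\id$. Then $\varphi(g)=n_gg$ for a $1$-cocycle $n:G\to V$. Write $V=\bigoplus_{i\in I}A_i$ additively, and let $G$ act on the disjoint union $\Xi=\bigsqcup_iA_i$ by
$$g*\xi=(n_g)_{\kappa(g)i}+g\xi g^{-1}\qquad(\xi\in A_i).$$
Let $\Xi_0$ be the set of zero elements of the $A_i$. Each $g*\Xi_0$ differs from $\Xi_0$ by a finite set. By property (T), the affine Hilbert space $1_{\Xi_0}+\ell^2(\Xi,\mathbb R)$ contains a $G$-invariant function $f$. The set $\Xi_1=\{f>1/2\}$ is $G$-invariant and differs from $\Xi_0$ by a finite set.

The set of $i$ with $|\Xi_1\cap A_i|\neq1$ is finite and invariant, hence empty. So $\Xi_1$ is the set of coordinates of an element $v\in V$. Its invariance means that $n_g=v-gvg^{-1}$ for all $g\in G$. Thus $\varphi$ is conjugation by $v$. \hfill$\blacksquare$
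\end{proof}

\section{Jones index sets}

Throughout this section, $G$ is a finitely generated ICC group with no proper subgroup of finite index, and we assume that every finite index bimodule over $\M=\L(G)$ is a direct sum of bimodules $\Hh_\gamma$. By Theorem \ref{A}, this applies to every $G\in\sC$.

We regard $G$ as a normal subgroup of $\Aut(G)$ and put $\Gamma=\Out(G)$. For a finite subgroup $K\leqslant\Gamma$, let $G_K\leqslant\Aut(G)$ be its preimage. Every nontrivial element of $\Aut(G)$ has an infinite $G$-conjugacy class, since its centralizer in $G$ is a proper subgroup. Hence each $G_K$ is ICC, and $\M'\cap\L(\Aut(G))=\mathbb C$.

Viewing $x\in\Gamma$ as a coset of $G$, set $\Hh_x=\ell^2(x)\subseteq\ell^2(\Aut(G))$. These $\M$-bimodules have both dimensions $1$. They are pairwise non-isomorphic, by the triviality of the relative commutant, and every $\Hh_\gamma$ is isomorphic to one of them. Multiplication gives associative isomorphisms $\Hh_x\otimes_\M\Hh_y\cong\Hh_{xy}$. So the category of finite index $\M$-bimodules is $\mathrm{Vec}_\Gamma$.

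For $x\in\Gamma$ fix a lift $\hat x\in\Aut(G)$, and let $\alpha_x$ be the automorphism of $\M$ implemented by $u_{\hat x}$.

\begin{lem}\label{neighbor}
Let ${}_\M\Hh_\Nn$ be an irreducible finite index bimodule. There are an amplification $\M_1\supseteq\M$ of $\Nn$ and a finite subgroup $F\leqslant\Gamma$ such that $\ind(\Hh)=[\M_1:\M]=|F|$ and each $\alpha_x$, $x\in F$, is implemented by a unitary in $\M_1$.
\end{lem}

\begin{proof}
Let $\M_1$ be the commutant of the right action of $\Nn$. Then $\M\subseteq\M_1$ is irreducible, of index $\ind(\Hh)$. The finite index $\M$-bimodule $L^2(\M_1)$ is a direct sum of bimodules $\Hh_x$. Let $F$ be the finite set of those $x$ that occur.

Embeddings of $\Hh_x$ correspond to nonzero vectors $\xi\in L^2(\M_1)$ with $\xi y=\alpha_x(y)\xi$ for all $y\in\M$. By irreducibility, such a $\xi$ is a multiple of a unitary, and it is unique up to a scalar. So each $x\in F$ occurs once, and $[\M_1:\M]=|F|$. Multiplying these unitaries shows that $F$ is a subgroup.
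\end{proof}

\begin{prop}\label{formula}
For every finite $K\leqslant\Gamma$ we have $\sI(\L(G_K))=\sJ(\Gamma,K)$. Moreover, $\sI_{\rm irr}(\M)$ is the set of orders of finite subgroups of $\Gamma$.
\end{prop}

\begin{proof}
We use \eqref{indexset}. Let $\Hh$ be a nonzero finite index $\L(G_K)$-$\Nn$ bimodule. Apply Lemma \ref{neighbor} to an irreducible $\M$-$\Nn$ subbimodule of $\Hh$. After amplifying $\Nn$, which does not change $\ind(\Hh)$, we may assume $\Nn=\M_1$.

As an $\M$-bimodule, $\Hh=\bigoplus_x\Hh_x^{\oplus m_x}$. Let $k\in K$ and $f\in F$. Left multiplication by $u_{\hat k}$, followed by right multiplication by a unitary implementing $\alpha_f$, carries the isotypic component of $\Hh_x$ onto that of $\Hh_{kxf}$. So $m_x$ is constant on each double coset $KxF$. Therefore
$$n=\sum_{x\in\Gamma}m_x=|Kx_1F|+\dots+|Kx_mF|$$
for some $x_1,\dots,x_m\in\Gamma$, not necessarily distinct. Both dimensions of $\Hh$ over $\M$ equal $n$. Hence
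$$\ind(\Hh)=\frac n{|K|}\cdot\frac n{|F|}\in\sJ(\Gamma,K).$$

Conversely, given $F$ and $x_1,\dots,x_m$, the space $\bigoplus_{l=1}^m\ell^2(G_K\hat x_lG_F)$ is an $\L(G_K)$-$\L(G_F)$ bimodule with exactly this index.

Finally, Lemma \ref{neighbor} shows that every element of $\sI_{\rm irr}(\M)$ is the order of a finite subgroup $F$. Each such order is attained by the irreducible $\M$-$\L(G_F)$ bimodule $\ell^2(G_F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $(G_j)_{j\in J}$ be the groups given by Theorem \ref{groups}. By Theorem \ref{A}, their factors are pairwise not virtually isomorphic and satisfy the assumptions of this section. So their bimodule categories are $\mathrm{Vec}_\Gamma$. Proposition \ref{formula} with $K=\{1\}$ gives both index sets.

Suppose now that $\Gamma=\{1\}$, and let $\Nn\subseteq\M=\L(G_j)$ be a finite index subfactor. By Lemma \ref{neighbor}, $\Nn$ is an amplification of $\M$. Up to isomorphism there is then only one irreducible finite index $\M$-$\Nn$ bimodule, and it has index $1$. If $L^2(\M)$ consists of $n$ copies of it, then $\Nn'\cap\M\cong\mathbb M_n(\mathbb C)$ and $[\M:\Nn]=n^2$. Hence $\M=\Nn\vee(\Nn'\cap\M)=\Nn\otimes\mathbb M_n(\mathbb C)$.
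\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Apply Theorem \ref{B} to the free product of the groups $\Z/d\Z$, $d\in\mathcal D$. Every finite subgroup is conjugate into a free factor, so the orders of the finite subgroups form the set $\mathcal D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Let $(G_j)_{j\in J}$ be given by Theorem \ref{groups}. The finite extensions $(G_j)_K$ are ICC and have property (T). By Proposition \ref{formula}, their factors have index set $\sJ(\Gamma,K)$. Each of these factors contains $\L(G_j)$ with finite index, so they are pairwise not virtually isomorphic.

For the converse, the subgroup $G_0$ is normal, finitely generated and ICC, and it has no proper subgroup of finite index. Its centralizer in $G$ is trivial because $G$ is ICC. So $G=(G_0)_K$ for the finite subgroup $K=G/G_0$ of the countable group $\Out(G_0)$, and Proposition \ref{formula} applies.
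\end{proof}

\end{document}
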